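\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\cM}{\mathcal{M}}

\begin{document}

\title{Every group lies in the family Lex}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that a surjective homomorphism of groups induces an isometric, split injective map on bounded cohomology, in all degrees and for all dual coefficient modules. So every group lies in Bouarich's family Lex, a property that Sun recently established for finitely generated $3$-manifold groups. For real coefficients, the result extends to homomorphisms with dense image in a locally compact second countable group. As an application, non-abelian free groups, and all finitely generated $3$-manifold groups that are not virtually polycyclic, have infinite-dimensional bounded cohomology in every degree at least two. The main step is to construct a multiplicative section of the homomorphism whose values are means.
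\end{abstract}

\maketitle

\section{Introduction}

In degree two, bounded cohomology has an exactness property that ordinary cohomology lacks. Let $H_b^n(\Gamma)$ denote the bounded cohomology of a group $\Gamma$ with trivial real coefficients. For any surjective homomorphism $\psi:\Lambda\to\Gamma$, the map $\psi^*:H_b^2(\Gamma)\to H_b^2(\Lambda)$ is injective (\cite{Bou1}) and preserves the norm (\cite{Hub}).

Bouarich studied the same property in higher degrees in \cite{Bou2}. In the terminology of \cite{FLM}, a group $\Gamma$ lies in the {\it family Lex} if $\psi^*:H_b^n(\Gamma)\to H_b^n(\Lambda)$ is injective for every $n$ and every surjection $\psi:\Lambda\to\Gamma$. Bouarich showed that this family contains free groups and Fuchsian groups, and that it contains any group having a normal Lex subgroup with amenable quotient. Further examples are listed in \cite[Section 3.2]{FLM}. The present work was prompted by the following theorem of Sun.

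\begin{theorem}[{\cite[Theorem 1.4 and Corollary 1.5]{Sun}}]\label{sun}
Every finitely generated $3$-manifold group lies in the family Lex.
\end{theorem}

Sun's proof constructs a sequence of subgroups that descends to a free group through finite and abelian quotients. Already $F_2\times F_2$ has no such sequence, where $F_r$ denotes the free group of rank $r$. Whether all groups lie in the family Lex is recorded as an open problem in \cite{FLM} and \cite{Sun}, and \cite{Sun} notes that even closure under free products was unknown. We solve this problem.

\begin{theorem}\label{main}
Let $\psi:\Lambda\to\Gamma$ be a surjective homomorphism of groups, and let $V$ be a dual Banach $\Gamma$-module. Then for every $n\geq 0$, the map
$$\psi^*:H_b^n(\Gamma;V)\to H_b^n(\Lambda;V)$$
has a linear left inverse that does not increase the seminorm. In particular, $\psi^*$ is injective and isometric, and every group lies in the family Lex.
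\end{theorem}

A group is {\it boundedly acyclic} if its real bounded cohomology vanishes in all positive degrees. Theorem \ref{main} immediately answers another question from \cite[Section 3.2]{FLM}.

\begin{corollary}\label{acyclic}
Every quotient of a boundedly acyclic group is boundedly acyclic.
\end{corollary}

Theorem \ref{main} can also be used to produce classes on $\Lambda$. The spaces $H_b^2(F_2)$ and $H_b^3(F_2)$ are infinite-dimensional (see \cite{Fri} and \cite{Som}), but it has been a long-standing problem whether $H_b^n(F_2)$ is non-zero for any $n\geq 4$. According to \cite{BF}, the vanishing of $H_b^4$ was also undecided for hyperbolic surfaces and hyperbolic $3$-manifolds. Cup products are the obvious candidates for non-zero classes, and many of them have been shown to vanish (\cite{BuM, Heu, AB, BF}). In the next statement, $\overline{H}{}_b^n$ is the quotient of $H_b^n$ by the subspace of classes with zero seminorm.

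\begin{theorem}\label{free}
Let $\Gamma$ be a non-abelian free group or, more generally, a group that surjects onto an acylindrically hyperbolic group. Then the following hold.
\begin{enumerate}
\item For every $n\geq 2$, the dimension of $\overline{H}{}_b^n(\Gamma)$ is at least $2^{\aleph_0}$.
\item For any integers $n_1,\dots,n_k\geq 2$, there are classes $\alpha_i\in H_b^{n_i}(\Gamma)$ such that $\alpha_1\cup\cdots\cup\alpha_k$ has positive seminorm.
\end{enumerate}
\end{theorem}

For the groups in Theorem \ref{sun}, this determines the dimension of bounded cohomology in every degree.

\begin{corollary}\label{threemanifold}
Let $\Gamma$ be a finitely generated $3$-manifold group and let $n\geq 2$. If $\Gamma$ is virtually polycyclic, then $H_b^n(\Gamma)=0$. Otherwise, both $H_b^n(\Gamma)$ and $\overline{H}{}_b^n(\Gamma)$ have dimension $2^{\aleph_0}$.
\end{corollary}

Our last result is a version of Theorem \ref{main} for the continuous bounded cohomology $H_{cb}^n$ of topological groups, with trivial real coefficients. Here surjectivity can be weakened to density of the image.

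\begin{theorem}\label{dense}
Let $G$ be a locally compact second countable group, let $\Lambda$ be a topological group (for instance a discrete one), and let $\rho:\Lambda\to G$ be a continuous homomorphism with dense image. Then for every $n\geq 0$, the map
$$\rho^*:H_{cb}^n(G)\to H_{cb}^n(\Lambda)$$
has a linear left inverse that does not increase the seminorm. In particular, $\rho^*$ is injective and isometric.
\end{theorem}

Farre proved in \cite{Far} that the degree-$3$ Borel class of a dense representation into $\mathrm{PSL}_m(\mathbb{C})$ has maximal seminorm, and he gave a conditional approach to volume classes in higher dimensions. Theorem \ref{dense} contains his result on Borel classes. It also shows that the volume class of any dense representation into $\mathrm{Isom}_+(\mathbb{H}^n)$ has maximal seminorm, for all $n\geq 2$.

The idea behind Theorem \ref{main} is as follows. The theorem is obvious if $\psi$ has a section that is a homomorphism. We show that such a section always exists once elements of $\Lambda$ are replaced by means, i.e.\ finitely additive probability measures. More precisely, there are means $s_g$ on the fibers $\psi^{-1}(g)$ such that $s_g*s_h=s_{gh}$ for all $g,h\in\Gamma$ (Proposition \ref{meansection}). Integrating a cochain against these means, one variable at a time, gives the left inverse. The means need not be invariant, so no amenability of the kernel is required. Theorem \ref{dense} needs a second construction of this kind, for commensurated subgroups (Proposition \ref{technical}).

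The semigroup argument that we use (Lemma \ref{idempotent}) is known in other settings. It is a form of the rigidity of Hamana's injective envelopes \cite{Ham}, or of the Furstenberg boundary \cite{KK}, and the triviality of ideal groups of convolution semigroups appears in \cite{CG}. Section \ref{technicalsection} is guided by the fact that the action of a commensurated subgroup on its Furstenberg boundary extends to the ambient group (cf.\ \cite{DG}). Our contribution is to turn this rigidity into maps of bounded cochain complexes. We do not address virtual poly-freeness, the other subject of \cite{Sun}.

Section \ref{preliminary} fixes notation for bounded cohomology and means. Theorem \ref{main} is proved in Section \ref{lexproof}, and Theorem \ref{free} and Corollary \ref{threemanifold} are deduced from it in Section \ref{freeproof}. Section \ref{technicalsection} treats commensurated subgroups, and Section \ref{denseproof} proves Theorem \ref{dense}.

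\section{Preliminary on bounded cohomology and means}\label{preliminary}

All vector spaces are real, and groups are discrete unless a topology is mentioned. General references for bounded cohomology are \cite{Fri} and \cite{Mon}.

\subsection{Bounded cohomology}

A {\it dual Banach $\Gamma$-module} is the dual $V=W^*$ of a Banach space $W$ on which $\Gamma$ acts by linear isometries, equipped with the dual action. The main example is $V=\R$ with the trivial action, which we omit from the notation.

Let $C_b^n(\Gamma;V)$ be the space of bounded functions $\Gamma^n\to V$, with the supremum norm. The coboundary of $f\in C_b^n(\Gamma;V)$ is $\delta f=\sum_{i=0}^{n+1}(-1)^i d_if$, where
\begin{align}\label{faces}
d_if(g_1,\dots,g_{n+1})=
\begin{cases}
g_1\cdot f(g_2,\dots,g_{n+1}) & \text{if } i=0,\\
f(g_1,\dots,g_ig_{i+1},\dots,g_{n+1}) & \text{if } 1\leq i\leq n,\\
f(g_1,\dots,g_n) & \text{if } i=n+1.
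\end{cases}
\end{align}
The cohomology of this complex is $H_b^*(\Gamma;V)$, and the seminorm of a class is the infimum of the norms of its representatives. A homomorphism $\psi:\Lambda\to\Gamma$ makes $V$ a $\Lambda$-module, and composition with $\psi$ gives a cochain map $\psi^*$ of norm at most $1$.

For a topological group $G$, we write $G^\delta$ for the underlying discrete group. The continuous cochains form a subcomplex $C_{cb}^*(G)\subset C_b^*(G^\delta)$, whose cohomology is $H_{cb}^*(G)$. The inclusion induces a map
$$j_G:H_{cb}^n(G)\to H_b^n(G^\delta).$$

In Sections \ref{technicalsection} and \ref{denseproof} we also use homogeneous cochains. If $\Lambda$ acts on a set $X$, the spaces $\ell^\infty(X^{n+1})^\Lambda$ of invariant bounded functions form a complex under
$$\delta F(x_0,\dots,x_{n+1})=\sum_{i=0}^{n+1}(-1)^iF(x_0,\dots,\widehat{x_i},\dots,x_{n+1}).$$
For $X=\Lambda$, the formula $F(a_0,\dots,a_n)=f(a_0^{-1}a_1,\dots,a_{n-1}^{-1}a_n)$ identifies this complex isometrically with $C_b^*(\Lambda)$. For a topological group, it matches continuous cochains with continuous cochains.

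\subsection{Means}\label{means}

A {\it mean} on a group $\Lambda$ is a positive linear functional $\mu$ on $\ell^\infty(\Lambda)$ with $\mu(1)=1$. The set $M(\Lambda)$ of all means is convex, and it is compact in the weak-$*$ topology. We write $\int f(x)\,d\mu(x)$ for $\mu(f)$. We say that $\mu$ is {\it concentrated on} $A\subset\Lambda$ if it takes the value $1$ on the characteristic function of $A$.

If $V=W^*$ is a dual Banach $\Gamma$-module and $f:\Lambda\to V$ is bounded, we define $\int f\,d\mu\in V$ by
$$\Big\langle\int f\,d\mu,\,w\Big\rangle=\int\langle f(x),w\rangle\,d\mu(x)\quad\text{for all } w\in W.$$
This integral is linear in $f$, and it commutes with the action of $\Gamma$ on $V$ since $\Gamma$ acts by adjoint operators. If $\mu$ is concentrated on $A$, then
\begin{align}\label{bound}
\Big\|\int f\,d\mu\Big\|\leq\sup_{x\in A}\|f(x)\|,
\end{align}
so the integral depends only on $f|_A$.

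The {\it convolution} of $\mu,\nu\in M(\Lambda)$ is the mean defined by
\begin{align}\label{convolution}
\int f\,d(\mu*\nu)=\int\Big(\int f(xy)\,d\nu(y)\Big)\,d\mu(x).
\end{align}
This is the Arens product (\cite{Are, Day}). By pairing with elements of $W$, we see that \eqref{convolution} also holds for $V$-valued functions. We need two properties of convolution.
\begin{enumerate}
\item It is associative. Indeed, both $(\lambda*\mu)*\nu$ and $\lambda*(\mu*\nu)$ send $f$ to $\iiint f(xyz)\,d\nu(z)\,d\mu(y)\,d\lambda(x)$.
\item For fixed $\nu$, the map $\mu\mapsto\mu*\nu$ is affine and weak-$*$ continuous. Indeed, the inner integral in \eqref{convolution} is a bounded function of $x$ that does not depend on $\mu$.
\end{enumerate}

In general, convolution is not continuous in $\nu$, and Fubini's theorem fails for means. We use neither. Iterated integrals are always evaluated from the inside out, and their order is never changed.

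\section{All groups are Lex}\label{lexproof}

In this section we prove Theorem \ref{main}. We begin with the lemma on convex semigroups mentioned in the introduction.

\begin{lemma}\label{idempotent}
Let $S\subset M(\Lambda)$ be a non-empty closed convex subset with $S*S\subset S$. Then there exists $u\in S$ such that $u*u=u$ and $u*m*u=u$ for all $m\in S$.
\end{lemma}

\begin{proof}
Call $L\subset S$ an {\it ideal} if it is non-empty, closed and convex, and $S*L\subset L$. The set $S$ is an ideal, and by compactness the intersection of a chain of ideals is an ideal. So Zorn's lemma gives a minimal ideal $L$.

Let $p\in L$. Then $q\mapsto q*p$ is a continuous affine map from the compact convex set $L$ to itself. By the Markov--Kakutani theorem, its fixed point set
$$L_p=\{q\in L\mid q*p=q\}$$
is non-empty. This set is closed and convex. If $m\in S$ and $q\in L_p$, then $m*q\in L$ and $(m*q)*p=m*(q*p)=m*q$. Hence $L_p$ is an ideal, and $L_p=L$ by minimality. We have shown that
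\begin{align}\label{leftzero}
q*p=q\quad\text{for all } p,q\in L.
\end{align}

Now take any $u\in L$. For $m\in S$ we have $m*u\in L$. The two identities follow from \eqref{leftzero} with $q=u$, and with $p=u$ and $p=m*u$ respectively.
\end{proof}

The next two propositions are stated for a topological group $G$, because Section \ref{denseproof} needs this generality. For Theorem \ref{main}, the reader may take $G$ discrete and $\rho$ surjective. Then item (1) below just says that $s_g$ is concentrated on $\rho^{-1}(g)$.

\begin{proposition}\label{meansection}
Let $\Lambda$ be a group, let $G$ be a topological group, and let $\rho:\Lambda\to G$ be a homomorphism with dense image. Then there are means $s_g\in M(\Lambda)$, for $g\in G$, such that the following hold.
\begin{enumerate}
\item For every neighborhood $U$ of $g$, the mean $s_g$ is concentrated on $\rho^{-1}(U)$.
\item $s_g*s_h=s_{gh}$ for all $g,h\in G$.
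\end{enumerate}
\end{proposition}

\begin{proof}
Let $M_g$ be the set of means that are concentrated on $\rho^{-1}(U)$ for every neighborhood $U$ of $g$. For a single $U$, this condition defines a closed convex subset of $M(\Lambda)$, which contains a Dirac mass since $\rho$ has dense image. These subsets have the finite intersection property. So $M_g$ is non-empty, closed and convex.

Let $\mu\in M_g$ and $\nu\in M_h$, and let $U$ be a neighborhood of $gh$. Choose neighborhoods $U_1$ of $g$ and $U_2$ of $h$ with $U_1U_2\subset U$. If $f$ is the characteristic function of $\rho^{-1}(U)$, then the inner integral in \eqref{convolution} equals $1$ for all $x\in\rho^{-1}(U_1)$, so the outer integral equals $1$. Thus
\begin{align}\label{graded}
M_g*M_h\subset M_{gh}.
\end{align}

In particular, Lemma \ref{idempotent} applies to $M_e$, where $e\in G$ is the identity. Let $u\in M_e$ be the resulting mean, and set
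$$S_g=u*M_g*u.$$
By \eqref{graded}, $S_g$ is a non-empty subset of $M_g$ and $S_g*S_h\subset S_{gh}$. By Lemma \ref{idempotent}, we have $S_e=\{u\}$, and $u*\mu=\mu=\mu*u$ for all $\mu\in S_g$.

We claim that each $S_g$ consists of a single mean. Let $\mu,\mu'\in S_g$, and pick $\nu\in S_{g^{-1}}$. Both $\mu*\nu$ and $\nu*\mu'$ lie in $S_e$, so both equal $u$. Hence
$$\mu=\mu*u=\mu*\nu*\mu'=u*\mu'=\mu'.$$

Define $s_g$ to be the unique element of $S_g$. Item (1) holds since $S_g\subset M_g$, and item (2) holds since $S_g*S_h\subset S_{gh}$.
\end{proof}

\begin{proposition}\label{transfer}
Let $\rho:\Lambda\to G$ be as in Proposition \ref{meansection}. Suppose either that $V=\R$, or that $G$ is discrete and $V$ is a dual Banach $G$-module. Then there is a cochain map
$$T:C_b^*(\Lambda;V)\to C_b^*(G^\delta;V)$$
of norm at most $1$, such that $T(\rho^*c)=c$ for every bounded continuous $c:G^n\to V$.
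\end{proposition}

\begin{proof}
In degree $0$, let $T$ be the identity of $V$. For $f\in C_b^n(\Lambda;V)$ with $n\geq 1$, define
\begin{align}\label{defT}
Tf(g_1,\dots,g_n)=\int\cdots\int f(x_1,\dots,x_n)\,ds_{g_n}(x_n)\cdots ds_{g_1}(x_1).
\end{align}
So $x_n$ is integrated first and $x_1$ last. The map $T$ is linear, and $\|Tf\|\leq\|f\|$ by \eqref{bound}. To prove that $T$ is a cochain map, we check that $Td_if=d_iTf$ at $(g_1,\dots,g_{n+1})$ for each operator $d_i$ in \eqref{faces}.

{\bf Case I.} Suppose that $i=0$. The integrand is $\rho(x_1)\cdot f(x_2,\dots,x_{n+1})$. Since integration commutes with the action on $V$, we get
$$Td_0f(g_1,\dots,g_{n+1})=\int\rho(x_1)\cdot Tf(g_2,\dots,g_{n+1})\,ds_{g_1}(x_1).$$
Either the action is trivial, or $s_{g_1}$ is concentrated on $\rho^{-1}(g_1)$. In both situations the right-hand side is $g_1\cdot Tf(g_2,\dots,g_{n+1})$.

{\bf Case II.} Suppose that $1\leq i\leq n$. Fix $x_1,\dots,x_{i-1}$, and for $y\in\Lambda$ put
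$$\varphi(y)=\int\cdots\int f(x_1,\dots,x_{i-1},y,x_{i+2},\dots,x_{n+1})\,ds_{g_{n+1}}(x_{n+1})\cdots ds_{g_{i+2}}(x_{i+2}),$$
with no integration if $i=n$. In the formula for $Td_if$, the integrals over $x_{n+1},\dots,x_{i+2}$ produce $\varphi(x_ix_{i+1})$. By \eqref{convolution} and Proposition \ref{meansection} (2), the next two integrals produce
$$\iint\varphi(x_ix_{i+1})\,ds_{g_{i+1}}(x_{i+1})\,ds_{g_i}(x_i)=\int\varphi\,d(s_{g_i}*s_{g_{i+1}})=\int\varphi\,ds_{g_ig_{i+1}}.$$
Integrating this identity over $x_{i-1},\dots,x_1$ gives
$$Td_if(g_1,\dots,g_{n+1})=Tf(g_1,\dots,g_ig_{i+1},\dots,g_{n+1}).$$

{\bf Case III.} Suppose that $i=n+1$. The integrand does not depend on $x_{n+1}$, so the innermost integral can be dropped. What remains is $Tf(g_1,\dots,g_n)$.

Finally, let $c:G^n\to V$ be bounded and continuous, let $(g_1,\dots,g_n)\in G^n$, and let $\epsilon>0$. Choose neighborhoods $U_i$ of $g_i$ such that $c$ differs from $c(g_1,\dots,g_n)$ by at most $\epsilon$ on $U_1\times\cdots\times U_n$. Since $s_{g_i}$ is concentrated on $\rho^{-1}(U_i)$, applying \eqref{bound} $n$ times gives
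$$\|T(\rho^*c)(g_1,\dots,g_n)-c(g_1,\dots,g_n)\|\leq\epsilon.$$
As $\epsilon$ is arbitrary, $T(\rho^*c)=c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Proposition \ref{transfer} to $\rho=\psi$ and the discrete group $G=\Gamma$. All cochains on $\Gamma$ are continuous, so $T\circ\psi^*=\id$. The map that $T$ induces on cohomology is the required left inverse. For $\alpha\in H_b^n(\Gamma;V)$ we get
$$\|\alpha\|=\|T\psi^*\alpha\|\leq\|\psi^*\alpha\|\leq\|\alpha\|,$$
so $\psi^*$ is isometric.
\end{proof}

\begin{remark}
Theorem \ref{main} fails for integer coefficients, as the surjection $\Z\to\Z/2\Z$ shows. We have $H_b^4(\Z/2\Z;\Z)=H^4(\Z/2\Z;\Z)\neq 0$. On the other hand, the coefficient sequence of $\Z\to\R\to\R/\Z$ and the amenability of $\Z$ give $H_b^4(\Z;\Z)\cong H^3(\Z;\R/\Z)=0$.
\end{remark}

\section{Bounded cohomology of free groups and $3$-manifold groups}\label{freeproof}

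In this section we prove Theorem \ref{free} and Corollary \ref{threemanifold}. We use the following known results.

\begin{proposition}\label{known}
\begin{enumerate}
\item The seminorm on $H_b^2(F_2)$ is a norm and makes it an infinite-dimensional Banach space, so its dimension is at least $2^{\aleph_0}$ (\cite[Chapter 2 and Corollary 6.7]{Fri}). The dimension of $\overline{H}{}_b^3(F_2)$ is $2^{\aleph_0}$ (\cite{Som}, \cite[Corollary 3]{FPS}).
\item For every $r\geq 1$, an acylindrically hyperbolic group contains a hyperbolically embedded subgroup $F_r\times K$ with $K$ finite (\cite{Osi}, \cite[Theorem 6.14]{DGO}).
\item Let $A$ be hyperbolically embedded in $\Gamma$ and let $n\geq 2$. Every class in the kernel of $H_b^n(A)\to H^n(A;\R)$ is the restriction of a class in $H_b^n(\Gamma)$ (\cite[Corollary 2]{FPS}).
\item The fundamental group of a compact $3$-manifold is virtually polycyclic, or is acylindrically hyperbolic, or has an infinite cyclic normal subgroup with acylindrically hyperbolic quotient (\cite[Theorem 2.8]{MO}).
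\end{enumerate}
\end{proposition}

For each $d\geq 2$, fix a closed oriented hyperbolic $d$-manifold (\cite{Bor}), with fundamental group $\Pi_d<\mathrm{Isom}_+(\mathbb{H}^d)$, and fix a point $o\in\mathbb{H}^d$. Let $w_d(h_1,\dots,h_d)$ be the signed volume of the geodesic simplex with vertices $o,h_1o,\dots,h_1\cdots h_do$. This is the usual bounded volume cocycle of $\Pi_d$, and we denote its class by $\omega_d\in H_b^d(\Pi_d)$. The cocycle $w_d$ vanishes whenever some $h_i$ is the identity. It is non-zero on the fundamental class, so there is a finite real cycle $z_d$ in the bar complex of $\Pi_d$ with $w_d(z_d)=1$.

As usual, the cross product of classes on the factors of a direct product is the cup product of their pullbacks. The next lemma is standard.

\begin{lemma}\label{cross}
For each $d\geq 2$ there is a constant $C$ such that $\|\alpha\|\leq C\|\alpha\times\omega_d\|$ for all $\alpha\in H_b^2(F_2)$. Here $\alpha\times\omega_d\in H_b^{d+2}(F_2\times\Pi_d)$.
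\end{lemma}

\begin{proof}
The shuffle product of $(g_1,\dots,g_p)\in F_2^p$ and $(h_1,\dots,h_d)\in\Pi_d^d$ is the signed sum of all shuffles of the sequences $((g_1,e),\dots,(g_p,e))$ and $((e,h_1),\dots,(e,h_d))$. It extends bilinearly to chains. Since $z_d$ is a cycle, it satisfies $\partial(c\times z_d)=(\partial c)\times z_d$. So the formula $(Jf)(c)=f(c\times z_d)$ defines maps
$$J:C_b^{p+d}(F_2\times\Pi_d)\to C_b^p(F_2)$$
that commute with $\delta$. For $p=2$, the norm of $J$ is at most $C=\binom{d+2}{2}\|z_d\|_1$.

If $a$ is a cocycle representing $\alpha$, then $\alpha\times\omega_d$ is represented by
$$f\big((g_1,h_1),\dots,(g_{d+2},h_{d+2})\big)=a(g_1,g_2)\,w_d(h_3,\dots,h_{d+2}).$$
This cocycle vanishes on every non-trivial shuffle, since one of the last $d$ entries of such a shuffle has the form $(g,e)$. Hence $Jf=w_d(z_d)\,a=a$. So $J$ sends $\alpha\times\omega_d$ to $\alpha$, and the inequality follows.
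\end{proof}

\begin{proof}[Proof of Theorem \ref{free}]
{\bf Step I.} We prove each assertion for a free group $F_r$ whose rank may depend on the degrees involved.

For $n=2,3$, item (1) holds for $F_2$ by Proposition \ref{known} (1). For $n\geq 4$, choose a surjection $\psi:F_r\to F_2\times\Pi_{n-2}$. By Theorem \ref{main} and Lemma \ref{cross},
$$\|\psi^*(\alpha\times\omega_{n-2})\|=\|\alpha\times\omega_{n-2}\|\geq\|\alpha\|/C$$
for all $\alpha\in H_b^2(F_2)$. So $H_b^2(F_2)$ embeds linearly in $\overline{H}{}_b^n(F_r)$, and item (1) holds for $F_r$ in degree $n$.

For item (2), let $\Pi=\Pi_{n_1}\times\cdots\times\Pi_{n_k}$ and $\omega=\omega_{n_1}\times\cdots\times\omega_{n_k}$. By the K\"unneth formula, $\omega$ is non-zero in ordinary real cohomology. So it takes the value $1$ on some finite cycle $z$, and $\|\omega\|\geq 1/\|z\|_1>0$. Choose a surjection $\psi:F_r\to\Pi$. Then $\psi^*\omega$ is a cup product of classes of degrees $n_1,\dots,n_k$, and it has positive seminorm by Theorem \ref{main}.

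{\bf Step II.} Suppose that $\Gamma$ is acylindrically hyperbolic.

Given $r$, take $F_r\times K<\Gamma$ as in Proposition \ref{known} (2). For $n\geq 2$ we have $H^n(F_r\times K;\R)=0$, so $H_b^n(\Gamma)\to H_b^n(F_r\times K)$ is onto by Proposition \ref{known} (3). As $F_r$ is a retract of $F_r\times K$, the restriction $H_b^n(\Gamma)\to H_b^n(F_r)$ is onto for all $n\geq 2$. Restriction preserves cup products and does not increase seminorms. So both assertions pass from the groups $F_r$ of Step I to $\Gamma$.

{\bf Step III.} Suppose that $\Gamma$ surjects onto an acylindrically hyperbolic group. The pullback preserves cup products, and it is isometric by Theorem \ref{main}. So both assertions for $\Gamma$ follow from Step II.
\end{proof}

\begin{proof}[Proof of Corollary \ref{threemanifold}]
A virtually polycyclic group is amenable, so its real bounded cohomology vanishes in positive degrees. Suppose that $\Gamma$ is not virtually polycyclic. By Scott's core theorem \cite{Sco}, $\Gamma$ is the fundamental group of a compact $3$-manifold. By Proposition \ref{known} (4), it has an acylindrically hyperbolic quotient, so Theorem \ref{free} gives the lower bound $2^{\aleph_0}$. This is also an upper bound, since $\Gamma$ is countable and thus $C_b^n(\Gamma)$ has cardinality $2^{\aleph_0}$.
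\end{proof}

\section{A technical result on commensurated subgroups}\label{technicalsection}

When $G$ is not discrete, the cochains $Tf$ in Proposition \ref{transfer} need not be continuous. To prove Theorem \ref{dense}, we must get back from $H_b^*(G^\delta)$ to $H_{cb}^*(G)$. This section provides the tool for doing so when $G$ is totally disconnected.

A subgroup $H<\Lambda$ is {\it commensurated} if $H\cap aHa^{-1}$ has finite index in $H$ for every $a\in\Lambda$. For normal $H$, the next proposition recovers Theorem \ref{main} with real coefficients.

\begin{proposition}\label{technical}
Let $H<\Lambda$ be a commensurated subgroup, let $X=\Lambda/H$, and let $p:\Lambda\to X$ be the projection. Then there is a cochain map
$$T:\ell^\infty(\Lambda^{*+1})^\Lambda\to\ell^\infty(X^{*+1})^\Lambda$$
of norm at most $1$ such that $T\circ p^*=\id$.
\end{proposition}

We need three lemmas. The first is the classical fact, due to Kakutani, that the identity is an extreme point among contractions.

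\begin{lemma}\label{extreme}
Let $A_1,\dots,A_k$ be linear operators of norm at most $1$ on a normed space. If their average is the identity operator $I$, then $A_1=I$.
\end{lemma}

\begin{proof}
Let $D=(A_1-I)/k$. The operators
$$A=I+D=\frac{(k-1)I+A_1}{k},\qquad B=I-D=\frac{I+A_2+\cdots+A_k}{k}$$
commute and have norm at most $1$. For every $n\geq 1$,
$$D=\frac{A-B}{2}\Big(\frac{A+B}{2}\Big)^n=\frac{1}{2^{n+1}}\sum_{j=0}^{n+1}\bigg(\binom{n}{j-1}-\binom{n}{j}\bigg)A^jB^{n+1-j}.$$
Since the binomial coefficients are unimodal, we get $\|D\|\leq 2^{-n}\binom{n}{\lfloor n/2\rfloor}$. This tends to $0$, so $D=0$.
\end{proof}

We regard each $x\in X$ as a subset of $\Lambda$. Its stabilizer $\Lambda_x$ is a conjugate of $H$, and it acts freely and transitively on the set $x$ by left multiplication. The intersection of finitely many stabilizers has finite index in each of them. For $g\in\Lambda$, define $L_g:\ell^\infty(x)\to\ell^\infty(gx)$ by $L_gf(a)=f(g^{-1}a)$.

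\begin{definition}
For $x,y\in X$, let $\cM(x,y)$ be the set of positive linear maps $\Phi:\ell^\infty(y)\to\ell^\infty(x)$ with $\Phi(1)=1$ that commute with $L_g$ for all $g$ in some finite-index subgroup of $\Lambda_x\cap\Lambda_y$. This subgroup may depend on $\Phi$.
\end{definition}

All these maps have norm $1$. Since $\Lambda_x\cap\Lambda_y$ acts freely on $x$, there is a $(\Lambda_x\cap\Lambda_y)$-equivariant map $r:x\to y$. Then $f\mapsto f\circ r$ belongs to $\cM(x,y)$, so this set is non-empty. Since all stabilizers are commensurable, we have
\begin{align}\label{category}
\cM(x,y)\,\cM(y,z)\subset\cM(x,z),\qquad L_g\,\cM(x,y)\,L_g^{-1}=\cM(gx,gy).
\end{align}

A mean $m\in M(H)$ acts on each $\ell^\infty(x)$ by
$$R_mf(a)=\int f(ah)\,dm(h).$$
These operators commute with all $L_g$, and $R_mR_{m'}=R_{m*m'}$ by \eqref{convolution}. Let $u$ be the mean given by Lemma \ref{idempotent} for $S=M(H)$, and let $P_x\in\cM(x,x)$ be the operator $R_u$ on $\ell^\infty(x)$. Then $P_x^2=P_x$ and $L_gP_xL_g^{-1}=P_{gx}$.

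\begin{lemma}\label{rigid}
For all $x\in X$ and $\Phi\in\cM(x,x)$, we have $P_x\Phi P_x=P_x$.
\end{lemma}

\begin{proof}
After conjugating by some $L_g$, we may assume that $x=H$. Write $P=P_x$. Let $H'<H$ be a finite-index subgroup whose action commutes with $\Phi$, and write $H=h_1H'\sqcup\cdots\sqcup h_kH'$ with $h_1=e$. The operators $\Phi_i=L_{h_i}\Phi L_{h_i}^{-1}$ are permuted under conjugation by $L_h$, for any $h\in H$. So their average $\Psi$ commutes with all these $L_h$.

Let $m\in M(H)$ be the mean $f\mapsto\Psi f(e)$. For $a\in H$ we have
$$\Psi f(a)=(L_{a^{-1}}\Psi f)(e)=(\Psi L_{a^{-1}}f)(e)=\int f(ah)\,dm(h).$$
Thus $\Psi=R_m$, and $P\Psi P=R_{u*m*u}=P$.

Let $E$ be the image of $P$. The maps $P\Phi_i|_E:E\to E$ have norm at most $1$, and we have just shown that their average is the identity of $E$. By Lemma \ref{extreme}, $P\Phi|_E=P\Phi_1|_E$ is the identity. This means that $P\Phi P=P$.
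\end{proof}

The next lemma plays the role of Proposition \ref{meansection}.

\begin{lemma}\label{kernel}
There are means $\kappa_{a,y}\in M(\Lambda)$, for $a\in\Lambda$ and $y\in X$, such that the following hold for all $f\in\ell^\infty(\Lambda)$, $a,g\in\Lambda$ and $y,z\in X$.
\begin{enumerate}
\item $\kappa_{a,y}$ is concentrated on $y$.
\item $\int\big(\int f\,d\kappa_{b,z}\big)\,d\kappa_{a,y}(b)=\int f\,d\kappa_{a,z}$.
\item $\int f(gb)\,d\kappa_{a,y}(b)=\int f\,d\kappa_{ga,gy}$.
\item If $f|_y$ is invariant under a finite-index subgroup of $\Lambda_y$, then $\int f\,d\kappa_{a,y}$ does not depend on $a$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that the non-empty set $P_x\,\cM(x,y)\,P_y$ has only one element. Let $K,K'$ belong to it, and pick $K''\in P_y\,\cM(y,x)\,P_x$. By \eqref{category} and Lemma \ref{rigid}, we have $KK''=P_x$ and $K''K'=P_y$. Hence
$$K=KP_y=KK''K'=P_xK'=K'.$$
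Denote this element by $K_{x,y}$. Its uniqueness and \eqref{category} imply that
\begin{align}\label{flat}
K_{x,y}K_{y,z}=K_{x,z},\qquad L_gK_{x,y}L_g^{-1}=K_{gx,gy}.
\end{align}

Define $\kappa_{a,y}$ by
$$\int f\,d\kappa_{a,y}=\big(K_{aH,y}(f|_y)\big)(a).$$
This is a mean satisfying item (1). Items (2) and (3) are restatements of the two identities in \eqref{flat}.

For item (4), suppose that $f|_y$ is invariant under a finite-index subgroup $H'<\Lambda_y$. Then $f'=P_y(f|_y)$ is also $H'$-invariant. Pick $b\in y$. Since $H'$ acts freely on $y$, there is an $H'$-equivariant map $r:y\to y$ whose image is the orbit $H'b$. Let $\Phi\in\cM(y,y)$ be composition with $r$. Then $\Phi f'$ is the constant function with value $f'(b)$. By Lemma \ref{rigid}, $f'=P_y\Phi f'$, so $f'$ is this constant function. Therefore $K_{x,y}(f|_y)=K_{x,y}f'$ is constant with value $f'(b)$ for every $x\in X$, which proves item (4).
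\end{proof}

\begin{proof}[Proof of Proposition \ref{technical}]
Let $F\in\ell^\infty(\Lambda^{n+1})^\Lambda$ and $x_0,\dots,x_n\in X$. Choose $a_{-1}\in\Lambda$, and define
\begin{multline}\label{defT2}
TF(x_0,\dots,x_n)\\
=\int\cdots\int F(a_0,\dots,a_n)\,d\kappa_{a_{n-1},x_n}(a_n)\cdots d\kappa_{a_0,x_1}(a_1)\,d\kappa_{a_{-1},x_0}(a_0).
\end{multline}

{\bf Step I.} The function $TF$ is independent of $a_{-1}$ and is $\Lambda$-invariant.

Let $f(a_0;x_1,\dots,x_n)$ be the result of the inner $n$ integrations in \eqref{defT2}. By Lemma \ref{kernel} (3) and the invariance of $F$, we have
$$f(ga_0;gx_1,\dots,gx_n)=f(a_0;x_1,\dots,x_n)\quad\text{for all } g\in\Lambda.$$
So as a function of $a_0$, it is invariant under $\Lambda_{x_0}\cap\cdots\cap\Lambda_{x_n}$, which has finite index in $\Lambda_{x_0}$. By Lemma \ref{kernel} (4), the value of \eqref{defT2} does not depend on $a_{-1}$. If we compute $TF(gx_0,\dots,gx_n)$ with the base point $ga_{-1}$, then Lemma \ref{kernel} (3) shows that it equals $TF(x_0,\dots,x_n)$.

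{\bf Step II.} The map $T$ commutes with $\delta$.

For $0\leq i\leq n+1$, let $F_i(a_0,\dots,a_{n+1})=F(a_0,\dots,\widehat{a_i},\dots,a_{n+1})$. It suffices to show that
\begin{align}\label{faceidentity}
TF_i(x_0,\dots,x_{n+1})=TF(x_0,\dots,\widehat{x_i},\dots,x_{n+1}).
\end{align}
For $i=n+1$, the innermost integrand is constant, so \eqref{faceidentity} holds. Suppose that $i\leq n$, and fix $a_{-1},\dots,a_{i-1}$. Neither $F_i$ nor the means used to integrate over $a_{n+1},\dots,a_{i+2}$ involve $a_i$. So these integrations produce a function $\varphi(a_{i+1})$ that does not depend on $a_i$. By Lemma \ref{kernel} (2), the next two integrations produce
$$\iint\varphi(a_{i+1})\,d\kappa_{a_i,x_{i+1}}(a_{i+1})\,d\kappa_{a_{i-1},x_i}(a_i)=\int\varphi(a_{i+1})\,d\kappa_{a_{i-1},x_{i+1}}(a_{i+1}).$$
Integrating over $a_{i-1},\dots,a_0$ gives \eqref{faceidentity}.

{\bf Step III.} By \eqref{bound}, $T$ has norm at most $1$. If $F=p^*c$, then $F$ has the constant value $c(x_0,\dots,x_n)$ on $x_0\times\cdots\times x_n$. So $TF=c$ by Lemma \ref{kernel} (1).
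\end{proof}

\section{Homomorphisms with dense image}\label{denseproof}

In this section we prove Theorem \ref{dense}. The following terminology will be convenient.

\begin{definition}
A {\it contraction} is a linear map between seminormed spaces that does not increase the seminorm. A contraction is {\it split} if it has a left inverse that is a contraction.
\end{definition}

A composition of split contractions is split. If $\alpha$ and $\beta$ are contractions and $\beta\circ\alpha$ is split, then $\alpha$ is split. We will also use the following known results.

\begin{proposition}\label{lcfacts}
Let $G$ be a locally compact second countable group.
\begin{enumerate}
\item If $K<G$ is a compact open subgroup, then pullback along $G\to G/K$ induces an isometric isomorphism from the cohomology of $\ell^\infty((G/K)^{*+1})^G$ to $H_{cb}^*(G)$ (\cite[Section 7.4]{Mon}).
\item If $R<G$ is a closed amenable normal subgroup, then $H_{cb}^*(G/R)\to H_{cb}^*(G)$ is an isometric isomorphism (\cite[Corollary 8.5.2]{Mon}).
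\item If $L<G$ is a closed subgroup and $G/L$ has a $G$-invariant probability measure, then the restriction $H_{cb}^*(G)\to H_{cb}^*(L)$ is split, by the transfer map (\cite[Proposition 8.6.2]{Mon}).
\item Let $R$ be the largest closed amenable normal subgroup of $G$. Then $G/R$ has an open finite-index subgroup isomorphic to $S\times D$, where $S$ is a connected semisimple Lie group with trivial center and $D$ is totally disconnected (\cite[Theorem 3.3.3]{BM}).
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{dense}]
In the first two steps we prove that $j_G:H_{cb}^n(G)\to H_b^n(G^\delta)$ is split.

{\bf Step I.} Suppose that $G$ is totally disconnected.

By van Dantzig's theorem, $G$ has a compact open subgroup $K$. Each $K\cap gKg^{-1}$ is open in the compact group $K$, so $K$ is commensurated. Under the isomorphism of Proposition \ref{lcfacts} (1), $j_G$ is the map induced by
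$$p^*:\ell^\infty((G/K)^{*+1})^G\to\ell^\infty(G^{*+1})^G.$$
This map is split by Proposition \ref{technical}, applied to $K<G^\delta$.

{\bf Step II.} Now let $G$ be any locally compact second countable group.

Take $R$, $S$ and $D$ as in Proposition \ref{lcfacts} (4), and let $\pi:G\to Q=G/R$ be the projection. By Borel's theorem \cite{Bor}, $S$ contains a cocompact lattice $\Delta$. The group $L=\Delta\times D$ is closed in $Q$ and totally disconnected. The space $Q/L$ has a $Q$-invariant probability measure, because $(S\times D)/L=S/\Delta$ has an invariant one and $S\times D$ has finite index in $Q$. In the identity
$$\res^{Q^\delta}_{L^\delta}\circ j_Q=j_L\circ\res^Q_L,$$
the right-hand side is split by Step I and Proposition \ref{lcfacts} (3). Hence $j_Q$ is split.

Let $\pi^\delta:G^\delta\to Q^\delta$ be the underlying surjection of discrete groups. In the identity
$$j_G\circ\pi^*=(\pi^\delta)^*\circ j_Q,$$
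the right-hand side is split by Theorem \ref{main} and the previous paragraph. By Proposition \ref{lcfacts} (2), $\pi^*$ is an isometric isomorphism. Hence $j_G$ is split.

{\bf Step III.} Let $\rho:\Lambda\to G$ be a continuous homomorphism with dense image.

Applying Proposition \ref{transfer} to $\Lambda^\delta\to G$, we get a contraction $T:H_b^n(\Lambda^\delta)\to H_b^n(G^\delta)$ such that
$$(T\circ j_\Lambda)\circ\rho^*=j_G.$$
Since $j_G$ is split, so is $\rho^*:H_{cb}^n(G)\to H_{cb}^n(\Lambda)$. This proves Theorem \ref{dense}.
\end{proof}

\begin{thebibliography}{Bou2}

\bibitem[AB]{AB} S. Amontova and M. Bucher, {\it Trivial cup products in bounded cohomology of the free group via aligned chains}, Forum Math. 34 (2022).

\bibitem[Are]{Are} R. Arens, {\it The adjoint of a bilinear operation}, Proc. Amer. Math. Soc. 2 (1951), 839--848.

\bibitem[Bor]{Bor} A. Borel, {\it Compact Clifford--Klein forms of symmetric spaces}, Topology 2 (1963), 111--122.

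\bibitem[Bou1]{Bou1} A. Bouarich, {\it Suites exactes en cohomologie born\'ee r\'eelle des groupes discrets}, C. R. Acad. Sci. Paris S\'er. I Math. 320 (1995), 1355--1359.

\bibitem[Bou2]{Bou2} A. Bouarich, {\it Exactitude \`a gauche du foncteur $H_b^n(-,\R)$ de cohomologie born\'ee r\'eelle}, Ann. Fac. Sci. Toulouse Math. (6) 10 (2001), 255--270.

\bibitem[BF]{BF} M. Bucher and R. Frigerio, {\it Cup products with volume classes in bounded cohomology}, arXiv:2611.32555.

\bibitem[BuM]{BuM} M. Bucher and N. Monod, {\it The cup product of Brooks quasimorphisms}, Forum Math. 30 (2018), 1157--1162.

\bibitem[BM]{BM} M. Burger and N. Monod, {\it Continuous bounded cohomology and applications to rigidity theory}, Geom. Funct. Anal. 12 (2002), 219--280.

\bibitem[CG]{CG} A. Chernikov and K. Gannon, {\it Definable convolution and idempotent Keisler measures, II}, Model Theory 2 (2023), 185--232.

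\bibitem[DGO]{DGO} F. Dahmani, V. Guirardel and D. Osin, {\it Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces}, Mem. Amer. Math. Soc. 245 (2017), no. 1156.

\bibitem[DG]{DG} X. Dai and E. Glasner, {\it On universal minimal proximal flows of topological groups}, Proc. Amer. Math. Soc. 147 (2019), 1149--1164.

\bibitem[Day]{Day} M. M. Day, {\it Amenable semigroups}, Illinois J. Math. 1 (1957), 509--544.

\bibitem[Far]{Far} J. Farre, {\it Borel and volume classes for dense representations of discrete groups}, arXiv:1811.12761.

\bibitem[FLM]{FLM} F. Fournier-Facio, C. L\"oh and M. Moraschini, {\it Bounded cohomology of finitely presented groups: vanishing, non-vanishing, and computability}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 25 (2024), 1169--1202.

\bibitem[Fri]{Fri} R. Frigerio, {\it Bounded cohomology of discrete groups}, Math. Surveys Monogr. 227, Amer. Math. Soc., 2017.

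\bibitem[FPS]{FPS} R. Frigerio, M. B. Pozzetti and A. Sisto, {\it Extending higher-dimensional quasi-cocycles}, J. Topol. 8 (2015), 1123--1155. Statements are numbered as in arXiv:1311.7633.

\bibitem[Ham]{Ham} M. Hamana, {\it Injective envelopes of $C^*$-dynamical systems}, Tohoku Math. J. (2) 37 (1985), 463--487.

\bibitem[Heu]{Heu} N. Heuer, {\it Cup product in bounded cohomology of the free group}, arXiv:1710.03193.

\bibitem[Hub]{Hub} T. Huber, {\it Rotation quasimorphisms for surfaces}, Ph.D. thesis, ETH Z\"urich.

\bibitem[KK]{KK} M. Kalantar and M. Kennedy, {\it Boundaries of reduced $C^*$-algebras of discrete groups}, J. Reine Angew. Math. 727 (2017), 247--267.

\bibitem[MO]{MO} A. Minasyan and D. Osin, {\it Acylindrical hyperbolicity of groups acting on trees}, Math. Ann. 362 (2015), 1055--1105; correction in Math. Ann. 373 (2019).

\bibitem[Mon]{Mon} N. Monod, {\it Continuous bounded cohomology of locally compact groups}, Lecture Notes in Math. 1758, Springer, 2001.

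\bibitem[Osi]{Osi} D. Osin, {\it Acylindrically hyperbolic groups}, Trans. Amer. Math. Soc. 368 (2016), 851--888.

\bibitem[Sco]{Sco} G. P. Scott, {\it Compact submanifolds of $3$-manifolds}, J. London Math. Soc. (2) 7 (1973), 246--250.

\bibitem[Som]{Som} T. Soma, {\it Bounded cohomology and topologically tame Kleinian groups}, Duke Math. J. 88 (1997), 357--370.

\bibitem[Sun]{Sun} H. Sun, {\it Two aspects of graph $3$-manifold groups}, arXiv:2607.04326.

\end{thebibliography}

\end{document}
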